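# Sparsifying the Inverse of a Directed Laplacian in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a nearly-linear time algorithm that approximates the inverse of the Laplacian of any Eulerian directed graph by a product of two sparse matrices. For every fixed accuracy, each factor has a polylogarithmic number of non-zero entries per vertex. Two factors are necessary, even for an undirected path.

The output is a preconditioner that is applied by two sparse multiplications, with no recursion and no triangular solves. It also lets one maintain every coordinate of an approximate solution, under changes to the right-hand side, in polylogarithmic time per operation.

The main step is a nearly-linear time algorithm that approximates the transfer current matrix of a graph by a sparse matrix in operator norm. The entries of this matrix are too expensive to sample, so we use random walks to choose the positions of the non-zero entries and boosting to choose their values.

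## 1 Introduction

Spielman and Teng [ST11] showed how to replace an undirected Laplacian by a sparse spectral approximation in nearly-linear time. Their goal was to apply its inverse quickly. We ask whether the inverse itself can be sparsified as fast, and whether this can be done for directed graphs.

The Laplacian of a directed graph with arc weights $w_{xy}\ge0$ acts on functions by
$$(Lg)(x)=\sum_y w_{xy}\,(g(x)-g(y)).$$
It is *Eulerian* if $L^T\mathbf 1=0$. In that case $U=(L+L^T)/2$ is an undirected Laplacian, and
$$\|g\|_L^2:=g^TLg=\tfrac12\sum_{x,y}w_{xy}(g(x)-g(y))^2 .$$
Undirected graphs are the case $L=L^T$. All our graphs are connected. We let $\kappa\geq 2$ be a known upper bound on the ratio of the largest weighted degree to the second smallest eigenvalue of $U$. If the weights lie in $[1,W]$, then $\kappa=O(n^3W)$ suffices.

**Theorem 1.1 (Sparse Inverse).** *Let $L$ be an Eulerian Laplacian with $n$ vertices and $m$ arcs, and let $\epsilon\in(0,1/2)$. In time $m\,(\epsilon^{-1}\log n\kappa)^{O(1)}$ one can compute matrices $Z_1,Z_2$ with $n$ rows, and an undirected Laplacian $F$, such that with high probability*

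- *(Z.1) every row of $Z_1$ and of $Z_2$ has $(\epsilon^{-1}\log n\kappa)^{O(1)}$ non-zero entries,*
- *(Z.2) $Z=Z_1Z_2^T$ satisfies $\|g-ZLg\|_F\le\epsilon\|g\|_F$ for all $g$, and*
- *(Z.3) $U\preccurlyeq F\preccurlyeq O(\kappa\log n)\,U$, with $F=L$ if the graph is undirected.*

For undirected graphs, (Z.2) and Cauchy–Schwarz give
$$(1-\epsilon)\,b^TL^+b\ \le\ b^TZb\ \le\ (1+\epsilon)\,b^TL^+b\qquad\text{for all } b\perp\mathbf 1. \tag{1}$$
The theorem has three immediate consequences.

1. Each step of the iteration $g\leftarrow g+Z_1Z_2^T(b-Lg)$ consists of three sparse multiplications and shrinks the error by a factor $\epsilon$.
2. Store $Z_2^Tb$. Changing an entry of $b$, or reading an entry of the approximate solution $Zb$, then takes $(\epsilon^{-1}\log n\kappa)^{O(1)}$ time. The guarantee holds for all $b\perp\mathbf 1$ at once, so the changes may be adaptive.
3. In an undirected graph, label each vertex by its rows of $Z_1$ and $Z_2$. By (1), for *every* vertex set $T$, the labels of $T$ alone give a $(1\pm\epsilon)$-approximation of the inverse of the Schur complement onto $T$.

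Our main tool may be useful elsewhere. If $L=B^TB$ for a weighted incidence matrix $B$, then $BL^+B^T$ is the *transfer current matrix*. We approximate it within $\eta$ in operator norm by an explicit sparse matrix, in time $m(\eta^{-1}\log n\kappa)^{O(1)}$. This is the undirected case of Theorem 9.1. We have not tried to optimize any exponents.

## 2 The Bigger Picture

Peng and Spielman [PS14] approximate the inverse of an undirected Laplacian by a chain of sparse matrices. Sparse Cholesky factorizations [KLP+16, KS16] and their Eulerian analogs [CKK+18, PS22] also give approximate inverses of nearly-linear size. In all of these, the number of stages needed to apply the operator grows with $n$ or $\kappa$. Random projections [SS08] give short labels, but they do not preserve $b^TL^+b$ for all $b$ at once.

Products of two sparse matrices have long been used as preconditioners [KY93, BT98], without guarantees for general graphs. For elliptic problems in fixed dimension, guarantees are given by multilevel preconditioners [BPX90] and by sparse factorizations of Green's matrices [SSO21]. We know of no published construction for general graphs, even undirected ones.

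Schild, Rao and Srivastava [SRS18] proved that the entrywise absolute value of the transfer current matrix has norm $O(\log^2n)$. Gurel-Gurevich, Nachmias and Sachdeva [GNS26] improved this to $O(\log n)$. These bounds imply that sampling entries gives a sparse approximation, but that procedure reads the dense matrix. The algorithmic difficulty is to avoid doing so.

We borrow several ideas:

- The auxiliary norm $F$ is from [CKK+18].
- Section 8 gives a smooth $\ell_2$ analog of Räcke's hierarchies [Räc02]. It intersects partitions from different levels, as in [LRW25], and expands functions as in [BPX90].
- Bounding the gradient of a random-walk kernel by entropy is the method of [BDKY15].
- Cauchy sketches were combined with Laplacian solvers in [GHR+24].
- Our boosting follows the pattern of dense model theorems [TTV09] and of approximate Carathéodory algorithms [MPVW17].

## 3 Outline

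Section 4 fixes notation, and Section 5 gives examples. Section 6 uses approximate Gaussian elimination to construct $F$ and to simulate long random walks. Section 7 proves an entropy inequality on which the next two sections rest.

Section 8 builds an auxiliary graph $H$, together with sparse functions that recover a potential from its differences across the edges of $H$. Section 9 sparsifies transfer current matrices. Section 10 adds a faint copy of $H$ to the input graph, sparsifies the transfer currents between the edges of $H$, and deduces Theorem 1.1.

## 4 Background and Notation

We count arithmetic operations on real numbers. In each statement, $\tilde O(\cdot)$ hides a polynomial in $\log n\kappa$ and in the reciprocal of that statement's accuracy parameter, if it has one. In Section 9 it also hides a polynomial in a parameter $\sigma$. We may assume these quantities are at most $n$, since otherwise dense linear algebra meets our bounds. "With high probability" means with probability $1-n^{-c}$, for any desired constant $c$.

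We write $\|M\|$ for the operator norm, $\|M\|_{HS}$ for the Hilbert–Schmidt norm, and $|M|$ for the entrywise absolute value. The notation $\|g\|_F$ always refers to the Laplacian $F$. Functions are restricted to subsets without comment.

Call a vertex set $I$ *dominant* if each of its vertices has at most half of its out-weight, and at most half of its in-weight, inside $I$.

**Theorem 4.1 (Peng–Song [PS22], with the sparsifiers of [CKP+17]).** *Let $L$ be Eulerian, with $n$ vertices and $m$ arcs. The following can be done with high probability.*

- *(a) Let $I$ be dominant and let $S$ be the Schur complement of $L$ onto $V\setminus I$. In time $m(\delta^{-1}\log n)^{O(1)}$ one can find a connected Eulerian Laplacian $\tilde S$ on $V\setminus I$ with $n(\delta^{-1}\log n)^{O(1)}$ arcs such that $|f^T(\tilde S-S)g|\le\delta\|f\|_S\|g\|_S$ for all $f,g$.*
- *(b) Given $b\perp\mathbf 1$, in time $m\log^{O(1)}n\cdot\log(1/\delta)$ one can find $g$ with $\|g-L^+b\|_L\le\delta\|L^+b\|_L$.*

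For $t>0$, the *resolvent* $K_t=(I+tL)^{-1}$ is doubly stochastic and has positive entries. The matrix $I+tL$ is a principal submatrix of an Eulerian Laplacian with one more vertex. So part (b) lets us multiply by $K_t$ and $K_t^T$ to inverse-polynomial accuracy. We set
$$|g|_t^2=\|g\|^2+t\|g\|_L^2=g^T(I+tL)g .$$

We use four standard tools.

- **Gaussian sketches.** Let $G$ have $d=O(\zeta^{-2}\log n)$ columns of independent $N(0,1/d)$ entries. For polynomially many fixed pairs of vectors, $|\langle G^Ta,G^Ta'\rangle-\langle a,a'\rangle|\le\zeta\|a\|\|a'\|$ with high probability.
- **Cauchy sketches [Ind06].** The median of $|\langle a,z\rangle|$ over $O(\log n)$ vectors $z$ of independent Cauchy entries lies in $[\frac12\|a\|_1,\frac32\|a\|_1]$ with high probability.
- **Matrix Bernstein [Tro12].** Let $M_i$ be independent, mean-zero matrices of polynomial size with $\|M_i\|\le a$. If $\sum\mathbf E M_iM_i^T$ and $\sum\mathbf EM_i^TM_i$ have norm at most $v$, then $\|\sum M_i\|=O(\sqrt{v\log n}+a\log n)$ with high probability.
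- **Smoothness [BCL94].** For $q\ge2$, the Schatten norm satisfies $\frac12(\|D+M\|_q^2+\|D-M\|_q^2)\le\|D\|_q^2+(q-1)\|M\|_q^2$. So $s\mapsto\|D+sM\|_q^2-(q-1)s^2\|M\|_q^2$ is concave. If $Y$ is the gradient of $\|\cdot\|_q$ at $D\ne0$, it follows that
$$\|D+M\|_q^2\le\|D\|_q^2+2\|D\|_q\langle Y,M\rangle+(q-1)\|M\|_q^2. \tag{2}$$

## 5 A few examples

### 5.1 Example 1: The path needs two factors

On a path, $b=e_i-e_j$ has $b^TL^+b=|i-j|$. Suppose $Z$ satisfies (1) and has $o(n^2)$ non-zero entries. A random choice then gives distinct $i,i'$ in the first tenth of the path and $j,j'$ in the last tenth on which $Z$ is diagonal. The pairs $(i,i')$ and $(j,j')$ show that the four diagonal entries sum to at most $0.3n$. The pairs $(i,j)$ and $(i',j')$ show that they sum to at least $0.8n$. So one sparse matrix is not enough.

When $n=2^k+1$, the linear function and the hat functions on dyadic intervals are orthogonal in $\|\cdot\|_L$. Thus $\sum\varphi\varphi^T/\|\varphi\|_L^2$ is an exact inverse modulo constants, and it factors with $k+1$ entries per row. Section 8 finds substitutes for hat functions in any graph.

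### 5.2 Example 2: Random walks do not estimate gradients

On a long path, adjacent rows of $K_t$ differ by $\Theta(t^{-1/2})$ in $\ell_1$. A few independent samples from each row say nothing about this difference, yet transfer currents are built from such differences. We will therefore use random walks only to locate entries, and not to estimate them.

### 5.3 Example 3: The directed cycle

On the directed cycle, the slowest Fourier mode has an eigenvalue of modulus $\Theta(1/n)$ for $L$ but $\Theta(1/n^2)$ for $U$. So $U$ does not control $L$. Eliminating every other vertex leaves a shorter directed cycle. Summing the undirected versions of all these cycles gives a graph $F$ with chords of lengths $2,4,8,\dots$, and this graph does control $L$.

## 6 Elimination Chains

A *$\delta$-chain* from $L$ to a non-empty set $T$ consists of sets $V=V_0\supset\dots\supset V_r=T$ and Eulerian Laplacians $L_i$ on $V_i$, with $L_0=L$. Write $\|g\|_i=\|g\|_{L_i}$, and let $S_{i+1}$ be the Schur complement of $L_i$ onto $V_{i+1}$. We require that

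- (C.1) $V_i\setminus V_{i+1}$ is dominant in $L_i$, and
- (C.2) $|f^T(L_{i+1}-S_{i+1})g|\le\delta\|f\|_{i+1}\|g\|_{i+1}$ for all $f,g$.

A chain with $r=O(\log n)$ can be built in time $m(\delta^{-1}\log n)^{O(1)}$. Select each vertex of $V_i\setminus T$ with probability $1/8$, and drop the selected vertices that violate dominance. By Markov's inequality, each vertex is kept with probability at least $1/16$. Repeat until a $1/32$ fraction is kept, and apply Theorem 4.1(a) with accuracy $\delta/2$. Once $|V_i|\le n^{1/3}$, use exact Schur complements.

Let $P_i$ be harmonic extension from $V_{i+1}$ to $V_i$ for $L_i$, and let $P_i^*$ be the same for $L_i^T$. Then
$$f^TL_i(P_ig)=f^TS_{i+1}g=(P_i^*f)^TL_i\,g. \tag{3}$$
Row $x$ of $P_i$ is the distribution of the first vertex of $V_{i+1}$ on the random walk of $L_i$ from $x$. By (C.1), it can be sampled in $O(\log n)$ steps with high probability.

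**Lemma 6.1 (Chains).** *Suppose $\delta\le(r+1)^{-3/2}/16$. Let $F=\sum_i(L_i+L_i^T)/2$ and $\rho=4(r+1)$.*

- *(E.1) If $|T|=1$, then $|f^TLg|\le5\|f\|_F\|g\|_F$ for all $f,g$.*
- *(E.2) For each $g\ne0$ vanishing on $T$, there is an $f\neq0$ vanishing on $T$ with $f^TLg\ge\|f\|_F\|g\|_F/\rho$.*
- *(E.3) If $Lu=0$ off $T$ and $\tilde u=P_0\cdots P_{r-1}(u|_T)$, then $\|u-\tilde u\|_L\le16(r+1)^{3/2}\delta\,\|u\|_L$.*

*Moreover, $U\preccurlyeq F\preccurlyeq O(\kappa r)U$.*

*Proof.* Let $I=V_i\setminus V_{i+1}$, and let $D$ be the diagonal of $(L_i)_{II}$. Block elimination gives
$$f^TL_ig=f^TS_{i+1}g+(L_i^Tf)_I^T\,(L_i)_{II}^{-1}\,(L_ig)_I .$$
Dominance implies $\|D^{1/2}(L_i)_{II}^{-1}D^{1/2}\|\le2$. Cauchy–Schwarz gives $\|D^{-1/2}(L_ig)_I\|^2\le2\|g\|_i^2$, and similarly for $f$. So the last term is at most $4\|f\|_i\|g\|_i$ in absolute value. Summing over $i$, and using (C.2) and $L_r=0$, proves (E.1).

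For (E.2), choose $j$ to maximize $\|g\|_j$, and let $f=P_0^*\cdots P_{j-1}^*(g|_{V_j})$. It agrees with $g$ on $V_j$. For $i<j$, (3) and (C.2) give $\|f\|_i^2\le(1+\delta)\|f\|_{i+1}^2$. Hence $\|f\|_i\le2\|g\|_j$ for every $i$. By (3) and (C.2) again,
$$f^TLg\ge(1-2r\delta)\|g\|_j^2\ge\|g\|_j^2/2 .$$
On the other hand, $\|f\|_F\|g\|_F\le2(r+1)\|g\|_j^2$.

For (E.3), the same reasoning gives $\|\tilde u\|_i\le2\|\tilde u\|_0$ for all $i$. If $f$ vanishes on $T$, then $f^TLu=0$ and $f^TL_r\tilde u=0$. So (3) and (C.2) give $|f^TL(\tilde u-u)|\le\delta\|f\|_F\|\tilde u\|_F$. By (E.2),
$$\|\tilde u-u\|_L\le\|\tilde u-u\|_F\le8(r+1)^{3/2}\delta\,\|\tilde u\|_L .$$
The coefficient is at most $1/2$, so $\|\tilde u\|_L\le2\|u\|_L$, and (E.3) follows.

Finally, Schur complements do not increase diagonal entries, and (C.2) increases them by a factor of at most $1/(1-\delta)$. So the degrees of $F$ are $O(r)$ times the largest degree of $L$, which gives the last claim. ∎

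**Lemma 6.2 (Sampler).** *Given $t$ and $\delta$, after $\tilde O(m)$ preprocessing one can sample in time $\tilde O(1)$ from any row of a stochastic matrix $\tilde K$ that satisfies*
$$|(K_t-\tilde K)f|_t\le\delta\|f\|\qquad\text{for all } f.$$

*Proof.* To the graph of $tL$, attach a new pendant vertex at every vertex by an undirected edge of weight one. Let $T$ be the set of pendants. The harmonic extension of $f$ from $T$ is $u=K_tf$. Its energy is
$$\|f-u\|^2+t\|u\|_L^2=\|f\|^2-|u|_t^2\le\|f\|^2 .$$
A function $g$ vanishing on $T$ has energy $|g|_t^2$. Apply (E.3) to a sufficiently accurate chain, and let $\tilde K$ consist of the rows of $P_0\cdots P_{r-1}$ indexed by $V$. ∎

## 7 The Entropy of the Resolvent

Let $L$ be Eulerian, $K=K_t$, $\psi(p)=p\ln(e/p)$ and $\Lambda=1+\ln n$. For $S\subseteq V$, define
$$\Psi_S(x)=\sum_{v\in S}\psi(K(x,v)),\qquad
J_S(x)=t\sum_yw_{xy}\sum_{v\in S}\frac{(K(x,v)-K(y,v))^2}{K(x,v)+K(y,v)} .$$

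**Lemma 7.1 (Entropy).** *Pointwise, $0\le\Psi_S\le\Lambda$ and $J_S\le2(I+tL)\Psi_S$. Moreover, $\sum_x\Psi_S(x)\le\Lambda|S|$ and $|\Psi_S|_t\le\Lambda\sqrt{|S|}$.*

*Proof.* The rows and columns of $K$ are probability distributions. This gives $0\le\Psi_S\le\Lambda$ and the bound on the sum. For $p>0$ and $q\ge0$,
$$\psi(p)-\psi(q)+\psi'(p)(q-p)=q\ln\frac qp-q+p\ \ge\ (\sqrt p-\sqrt q)^2\ \ge\ \frac{(p-q)^2}{2(p+q)} .$$
Take $p=K(x,v)$. Add this inequality for $q=I(x,v)$ with weight $1$, and for $q=K(y,v)$ with weights $tw_{xy}$. The terms containing $\psi'$ cancel, because $(I+tL)K=I$. Since $\psi(I(x,v))\ge0$, summing over $v\in S$ gives the bound on $J_S$.

In particular $(I+tL)\Psi_S\ge0$. So $|\Psi_S|_t^2\le\Lambda\,\mathbf 1^T(I+tL)\Psi_S\le\Lambda^2|S|$. ∎

## 8 Hierarchies of Partitions

In this section $F$ is an undirected Laplacian with $n$ vertices and $m$ edges, scaled to have largest degree $1$. The symbols $\kappa$, $w_{xy}$ and $K_t$ refer to $F$. We use the same letter for an undirected graph and its Laplacian.

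**Theorem 8.1 (Hierarchy).** *In time $\tilde O(m)$, with high probability, one can compute a connected graph $H$ on a set $V'\supseteq V$ and a function $\varphi_e:V\to[0,1]$ for each of its $\tilde O(n)$ edges, with the following properties. Here $\Delta$ and $\Theta$ are $\tilde O(1)$.*

- *(H.1) Each vertex lies in the support of at most $\Delta$ of the $\varphi_e$.*
- *(H.2) For each $h$ on $V'$, the function $\sum_{e=(a,b)}(h(a)-h(b))\varphi_e$ differs from $h|_V$ by a constant.*
- *(H.3) The weight $w_e$ of $e$ satisfies $w_e\ge\|\varphi_e\|_F^2$ and $(n\kappa)^{-O(1)}\le w_e\le(n\kappa)^{O(1)}$.*
- *(H.4) Each $g$ on $V$ has an extension $h$ to $V'$ with $\|h\|_H^2\le\Theta\|g\|_F^2$.*

The construction uses partitions of unity made from the exponential shifts of [MPX13, EN17].

**Lemma 8.2 (Partition of Unity).** *Given positive edge lengths $\ell$, in time $\tilde O(m)$ one can compute non-negative functions $\varphi_a$ summing to $1$ such that, with high probability,*

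- *(P.1) each vertex lies in $O(\log n)$ supports,*
- *(P.2) each support has diameter at most $1$ in the shortest-path metric, and*
- *(P.3) $\sum_a|\varphi_a(x)-\varphi_a(y)|\le O(\log^2n)\,\ell(x,y)$ for each edge $xy$.*

*Proof.* Give each vertex $a$ an independent exponential variable $s_a$ of mean one. With high probability all are at most $c\ln n$, for a suitable constant $c$. Put $\beta=2(c\ln n+1)$ and
$$f_a(x)=s_a-\beta\,\mathrm{dist}(a,x),\qquad f^*=\max_af_a,\qquad \theta_a=(f_a-f^*+1)_+ .$$
Let $\varphi_a=\theta_a/\sum_{a'}\theta_{a'}$. The denominator is at least $1$.

Fix $x$, and condition on the $(i+1)$st largest value of $f_a(x)$ and on which values exceed it. By memorylessness, more than $i$ of the $\theta_a(x)$ are positive with probability at most $(1-1/e)^i$. This proves (P.1).

Since $f^*\ge0$, $\theta_a(x)>0$ implies $\mathrm{dist}(a,x)\le1/2$, which proves (P.2). Each $\theta_a$ is $2\beta$-Lipschitz, and normalizing at most doubles $\ell_1$ distances. Together with (P.1), this proves (P.3).

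If $\theta_a(x)>0$, then $\theta_a$ is positive along a shortest path from $a$ to $x$. So we may run Dijkstra's algorithm from all sources together and discard each pair $(a,x)$ with $\theta_a(x)=0$. By (P.1), this takes time $\tilde O(m)$. ∎

> **Hierarchy$(F)$**
> 1. Set $t_j=2^{j-1}$, and let $k$ be least with $t_k\ge2\kappa\sqrt n$. Write $K_j=K_{t_j}$ and $\ell_j(x,y)=\|K_j(x,\cdot)-K_j(y,\cdot)\|_1$.
> 2. For $0<j<k$, use Cauchy sketches to find edge lengths $\tilde\ell_j>0$ with $\ell_j\le\tilde\ell_j\le3\ell_j+1/t_k$. Let level $j$ be the partition of unity that Lemma 8.2 gives for $\tilde\ell_j$.
> 3. Let level $0$ consist of the indicators of single vertices, and let level $k$ consist of the function $\mathbf 1$. Set $\tilde\ell_0=2$ and $\tilde\ell_k=0$.
> 4. Let $H$ have a vertex for each non-zero function in each level, identifying level $0$ with $V$. Join $a$ at level $j$ to $b$ at level $j+1$ if $\varphi_a\varphi_b\ne0$. For this edge $e$, set $\varphi_e=\varphi_a\varphi_b$ and $w_e=\|\varphi_e\|_F^2+1/(\kappa n\Delta)$, where $\Delta=O(k\log^2n)$ is the bound in (H.1).

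Step 2 needs $O(k\log n)$ multiplications by resolvents. The term $1/t_k$ absorbs the error of the solver.

Only (H.4) is difficult. It rests on the following Carleson-type inequality. For a function $g$, put
$$\mathrm{osc}_t(x)=\sum_vK_t(x,v)\,(g(x)-g(v))^2 .$$

**Lemma 8.3 (Oscillation).** *If $\nu\ge0$ and $tK_t\nu\le a$ pointwise, then $\sum_x\nu(x)\,\mathrm{osc}_t(x)\le3a\|g\|_F^2$.*

*Proof.* Let $K=K_t$, $u=Kg$ and $z=K(g^2)-u^2$. Then $\mathrm{osc}_t=z+(g-u)^2$. Using $tFu=g-u$, we compute
$$((I+tF)z)(x)=(g(x)-u(x))^2+t\sum_yw_{xy}(u(x)-u(y))^2=:f(x).$$
Diagonalizing $F$ shows that both $\|g-u\|^2+t\|u\|_F^2$ and $|g-u|_t^2$ are at most $t\|g\|_F^2$. Since $K$ is symmetric and $f\ge0$,
$$\nu^Tz=(K\nu)^Tf\le(a/t)\sum_xf(x)\le2a\|g\|_F^2 .$$
The non-negative matrix $K\,\mathrm{diag}(\nu)$ has row sums at most $a/t$, so $\mathrm{diag}(\nu)\preccurlyeq(a/t)(I+tF)$. Hence $\sum_x\nu(x)(g(x)-u(x))^2\le a\|g\|_F^2$. ∎

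*Proof of Theorem 8.1.* Properties (H.1) and (H.3) and the running time are immediate. The graph is connected because every vertex below level $k$ has a neighbor one level up. The edges between levels $j$ and $j+1$ contribute $\sum_ah(a)\varphi_a-\sum_bh(b)\varphi_b$ to the sum in (H.2), so that sum telescopes.

Fix $g$. Write $\mathrm{osc}_j=\mathrm{osc}_{t_j}$ for $j\geq1$, and $\mathrm{osc}_0=0$. For $a$ at level $j$, let $x_a$ minimize $\mathrm{osc}_j$ on the support of $\varphi_a$, and set $h(a)=g(x_a)$. We claim that
$$(g(x)-h(a))^2\le8\,\mathrm{osc}_j(x)\qquad\text{whenever }\varphi_a(x)>0. \tag{4}$$
This is trivial for $j=0$. Otherwise $\ell_j(x,x_a)\le1$. For $j<k$ this follows from (P.2). For $j=k$ it holds because each row of $K_k$ is within $\sqrt n\,\kappa/t_k\le1/2$ of uniform in $\ell_1$.

Thus the pointwise minimum of $K_j(x,\cdot)$ and $K_j(x_a,\cdot)$ has mass at least $1/2$. Summing
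$$(g(x)-g(x_a))^2\le2(g(x)-g(v))^2+2(g(x_a)-g(v))^2$$
against this minimum proves (4).

Let $\Gamma_j(x)=\sum_yw_{xy}\tilde\ell_j(x,y)^2$. We next claim that
$$t_iK_i\Gamma_j\le O(\Lambda)\qquad\text{for } i\ge1 \text{ and } |i-j|\le1. \tag{5}$$
This is clear for $j=0$ and $j=k$. For other $j$, the additive term in $\tilde\ell_j$ contributes $O(1)$. So it suffices to treat $\Gamma(x)=\sum_yw_{xy}\ell_j(x,y)^2$.

By Cauchy–Schwarz and Lemma 7.1 at $t=t_j$, we have $t_j\Gamma\le2J_V\le4(I+t_jF)\Psi_V$. As $t_i/t_j\le2$, this gives
$$t_i\Gamma\le4(I+t_iF)\Psi_V+4\Psi_V .$$
Applying $K_i$ proves (5).

Now consider the edges $e=(a,b)$ of $H$ between levels $j$ and $j+1$, and an edge $xy$ of $F$. By (P.3),
$$\sum_e|\varphi_e(x)-\varphi_e(y)|\le O(\log^2n)\,(\tilde\ell_j+\tilde\ell_{j+1})(x,y).$$
If $\varphi_e(x)\ne\varphi_e(y)$, then one endpoint $z\in\{x,y\}$ lies in the supports of both $\varphi_a$ and $\varphi_b$. By (4), $(h(a)-h(b))^2\le16(\mathrm{osc}_j+\mathrm{osc}_{j+1})(z)$. Therefore
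$$\sum_e\|\varphi_e\|_F^2\,(h(a)-h(b))^2\le O(\log^4n)\sum_x(\Gamma_j+\Gamma_{j+1})(x)\,(\mathrm{osc}_j+\mathrm{osc}_{j+1})(x).$$
By (5) and Lemma 8.3, this is $O(\log^5n)\|g\|_F^2$.

There are at most $n\Delta$ edges in $H$. So the additive terms in their weights contribute at most $(\max g-\min g)^2/\kappa\le2\|g\|_F^2$. Hence (H.4) holds with $\Theta=O(k\log^5n)$. ∎

## 9 Sparsifying Transfer Currents

**Theorem 9.1 (Transfer Currents).** *Let $L$ be an Eulerian Laplacian with $n$ vertices and $m$ arcs such that*
$$|f^TLg|\le\sigma\|f\|_L\|g\|_L\qquad\text{for all } f,g. \tag{6}$$
*Let $B$ have a row $\sqrt{w_e}(e_x-e_y)^T$ for each edge $e=xy$ of a simple undirected graph whose weights satisfy $w_e\le\min(w_{xy},w_{yx})$. Given $\eta\in(0,1)$, in time $\tilde O(m)$ one can compute matrices $X_1,X_2$ with $\tilde O(1)$ non-zero entries per row such that, with high probability,*
$$\|X_1+X_2^T-BL^+B^T\|\le\eta .$$

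For undirected graphs, (6) holds with $\sigma=1$.

We will express $BL^+B^T$ through the matrices
$$C_t=\sqrt t\,BK_t .$$
Each has norm at most $1$, because $\|C_tf\|^2\le|K_tf|_t^2=f^TK_tf\le\|f\|^2$. In the next two subsections we fix $t$, write $C=C_t$ and $K=K_t$, and sparsify $C$.

### 9.1 Passing one test

A *test* consists of vectors $y_e,q_v\in\mathbb R^d$ with $\sum_e\|y_e\|^2=\sum_v\|q_v\|^2=1$. The *score* of a matrix $M$ is
$$M[y,q]=\sum_{e,v}M_{ev}\langle y_e,q_v\rangle .$$
It is at most $\|M\|$. We show that when $C$ scores well, random walks find a sparse matrix that scores reasonably well. Given $\eta$, set
$$k=\lceil\log_2(32n/\eta^2)\rceil,\qquad\tau=\frac{32k^2}{\eta^2},\qquad\omega=\frac1{8\tau\Lambda},\qquad\delta=\frac{\omega}{\tau\sigma\Lambda}.$$
Let $\tilde K$ be the matrix of Lemma 6.2 for this $\delta$.

Write $\alpha_e=\|y_e\|^2$, $\beta_v=\|q_v\|^2$ and $\hat q_v=q_v/\|q_v\|$, with $\hat q_v=0$ if $q_v=0$. We evaluate a function at an edge by averaging over its endpoints. For example, $K(e,v)=(K(x,v)+K(y,v))/2$ for $e=xy$.

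> **Respond$(y,q)$**
> 1. Set $N=4n/\omega^2$. Give each edge $e$ a total of $n_e=\lceil N\alpha_e\rceil$ tokens.
> 2. Independently send each token $s$ of $e$ to a vertex $v$ drawn from $\tilde K(e,\cdot)$, and set $z_s=\langle y_e,\hat q_v\rangle/\sqrt{n_e}$.
> 3. Let $\hat\mu_v$ be the sum of $z_s^2$ over the tokens at $v$.
> 4. Return the matrix $A$ in which $A_{ev}$ is the sum of $z_s/\sqrt{n_e\hat\mu_v}$ over the tokens of $e$ at $v$. Use $0$ if $\hat\mu_v=0$.

**Lemma 9.2 (Respond).** *The matrix $A$ has $\tilde O(m)$ non-zero entries, and $\||A|\|\le1$. If $C[y,q]\ge\eta$, then $A[y,q]\ge\omega$ with probability at least $1/2$.*

*Proof.* There are at most $N+m$ tokens. The matrix $|A|$ is entrywise at most a product of two matrices. The first is indexed by edges and tokens and has entries $1/\sqrt{n_e}$. The second is indexed by tokens and vertices and has entries $|z_s|/\sqrt{\hat\mu_v}$. The non-zero rows of the first are orthonormal, as are the non-zero columns of the second. So $\||A|\|\le1$. Also,
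$$A[y,q]=\sum_v\sqrt{\beta_v\hat\mu_v}\ \ge\ \sum_v\min(\beta_v,\hat\mu_v).$$

The expectation of $\hat\mu_v$ is $\mu_v=\sum_e\tilde K(e,v)\langle y_e,\hat q_v\rangle^2$, and $\sum_v\mu_v\le1$. Since $z_s^2\le1/N$, the variance of $\hat\mu_v$ is at most $\mu_v/N$. Hence
$$\mathbf E\sum_v|\hat\mu_v-\mu_v|\le\sqrt{n/N}=\omega/2 .$$
By Markov's inequality, it suffices to prove that
$$\sum_v\min(\beta_v,\mu_v)\ge2\omega. \tag{7}$$

Suppose that (7) fails. Discard every $v$ with $\mu_v\ge\beta_v$ or $\beta_v<\eta^2/(16n)$. The discarded $\beta_v$ sum to at most $2\omega+\eta^2/16\le\eta^2/8$. So these columns contribute at most $\eta/2$ to $C[y,q]$.

Divide the remaining vertices into $k$ dyadic classes according to $\beta_v$. Some class $S$, on which $\beta\le\beta_v<2\beta$, contributes at least $\eta/(2k)$. Note that $\beta|S|\le1$. Put
$$I_e=\sum_{v\in S}\frac{C_{ev}^2}{K(e,v)},\qquad m_e=\sum_{v\in S}K(e,v)\langle y_e,\hat q_v\rangle^2\le\alpha_e .$$
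By Cauchy–Schwarz,
$$\frac\eta{2k}\le\sum_e\sqrt{2\beta I_em_e}. \tag{8}$$

For each vertex $x$ we have $\sum_{e\ni x}I_e\le2J_S(x)$. So Lemma 7.1 gives $\sum_eI_e\,\xi(e)\le2\xi^T(I+tL)\Psi_S$ for every non-negative function $\xi$ on $V$. Taking $\xi=\mathbf 1$ gives the first inequality below. Using (6) and the bound on $|\Psi_S|_t$ gives the second:
$$\sum_eI_e\le2\Lambda|S|,\qquad\sum_eI_e\,\xi(e)\le2\sigma\Lambda\sqrt{|S|}\;|\xi|_t. \tag{9}$$

Call $e$ *light* if $\alpha_e\le\tau\beta I_e$. The other edges contribute at most $\sqrt{2/\tau}\sum_e\alpha_e=\eta/(4k)$ to (8). For the light edges, Cauchy–Schwarz and (9) then give $\eta/(4k)\le2(\Lambda\sum_{\text{light}}m_e)^{1/2}$. That is,
$$\sum_{e\text{ light}}m_e\ge4\omega .$$

It remains to pass from $K$ to $\tilde K$. Define $\tilde m_e$ like $m_e$, with $\tilde K$ in place of $K$. Let $f$ be the matrix-valued function equal to $\hat q_v\hat q_v^T$ on $S$ and to zero elsewhere, and put
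$$\xi(x)=\|((K-\tilde K)f)(x)\|_{HS}.$$
Then $|m_e-\tilde m_e|\le\alpha_e\,\xi(e)$. Taking norms does not increase differences across arcs. So Lemma 6.2, applied to each entry of $f$, gives $|\xi|_t\le\delta\sqrt{|S|}$. By (9),
$$\sum_{e\text{ light}}|m_e-\tilde m_e|\le\tau\beta\cdot2\sigma\Lambda\delta|S|\le2\omega .$$
Hence $\sum_{v\in S}\mu_v=\sum_e\tilde m_e\ge2\omega$. Since $\mu_v<\beta_v$ on $S$, this contradicts the failure of (7). ∎

The quantities $I_e$ appear only in the analysis. The algorithm never estimates them, or any entry of $C$.

### 9.2 Passing all tests

**Lemma 9.3 (Boost).** *In time $\tilde O(m)$ one can compute an explicit matrix $\tilde C$ such that, with high probability, $\|\tilde C-C\|\le6\eta$ and $\||\tilde C|\|\le1/\omega$.*

> **Boost$(t,\eta)$**
> 1. Let $p$ be the least even integer that is at least $\log_2(m+n)$. Set $w=\sqrt{18p}/\omega$, $s=\lceil w^2/\eta^2\rceil$ and $D_0=0$.
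> 2. For $i=1,\dots,s$, with $D=D_{i-1}$:
>    - a. Let $P=(DD^T)^{p/2}$ and $Q=D^T(DD^T)^{p/2-1}$. Draw a Gaussian sketch $G$ with $\zeta=\eta\omega$. Normalize the rows of $PG$ and of $QG$ to a test $(y,q)$. If $D=0$, use any test.
>    - b. If $C[y,q]\le\eta$, set $A_i=0$. Otherwise repeat Respond until $A[y,q]\ge\omega$, and set $A_i=(C[y,q]/A[y,q])\,A$.
>    - c. Set $D_i=D+C-A_i$.
> 3. Return $\tilde C=\frac1s\sum_iA_i$.

*Proof.* The matrix $D_i=iC-\sum_{j\le i}A_j$ is never formed. Multiplying it by a vector takes one solve and $\tilde O(m)$ further time, which gives the running time. In every round, $\||A_i|\|\le1/\omega$ and $(C-A_i)[y,q]\le\eta$. In Schatten norm, $\|C-A_i\|_{2p}\le\sqrt2(1+1/\omega)\le3/\omega$.

We prove by induction that
$$\|D_i\|_{2p}\le5\eta i+w\sqrt i. \tag{10}$$
If $\|D\|_{2p}\le1$, then (10) follows from the triangle inequality, whichever test is used.

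Otherwise, divide $P$ by $\|D\|_{2p}^p$ and $Q$ by $\|D\|_{2p}^{p-1}$. Then $Y=PQ^T$ is the gradient of $\|\cdot\|_{2p}$ at $D$. Also $\|P\|_{HS}=1$, and Hölder's inequality gives $\|Q\|_{HS}\le\sqrt2$.

Let $\tilde Y=PGG^TQ^T$. With high probability, the sketch preserves the inner products among all rows of $P$, $Q$ and $C^TP$. In that case
$$|\langle A_i,\tilde Y-Y\rangle|\le\sqrt2\,\zeta\,\||A_i|\|,\qquad|\langle C,\tilde Y-Y\rangle|\le\sqrt2\,\zeta,\qquad\|PG\|_{HS}\|QG\|_{HS}\le2 .$$
The first bound is derived entry by entry, so it is valid even though $A_i$ depends on $G$. It follows that
$$\langle C-A_i,Y\rangle\le(2+2\sqrt2)\eta<5\eta .$$
The slack here absorbs the errors of the solver, since $\|D\|_{2p}>1$ and $P,Q$ have degree $O(\log n)$ in $D$.

By (2),
$$\|D_i\|_{2p}^2\le\|D\|_{2p}^2+10\eta\|D\|_{2p}+w^2 .$$
Substituting the inductive bound for $\|D\|_{2p}$ yields (10). Finally, $C-\tilde C=D_s/s$ has norm at most $5\eta+w/\sqrt s\le6\eta$. ∎

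### 9.3 Sampling a product

**Lemma 9.4 (Product).** *Let $M,M'$ be explicit matrices with the same dimensions and at most $m$ rows, and suppose $\||M|\|\,\||M'|\|\le a$, where $a\ge\eta$. One can compute $X_1,X_2$, each with $s=O(a^2\eta^{-2}\log n)$ non-zero entries per row, such that $\|X_1+X_2^T-MM'^T\|\le\eta$ with high probability. The time is nearly linear in the input size plus $ms$.*

*Proof.* Let $Q=|M||M'|^T$, let $\hat Q=\begin{pmatrix}0&Q\\Q^T&0\end{pmatrix}$, and let $k=\lceil\log_2 2m\rceil$. Compute
$$\binom u{u'}=\sum_{i=0}^{k}\Big(\frac{\hat Q}{2a}\Big)^i\mathbf 1 .$$
The entries of $(\hat Q/2a)^{k+1}\mathbf 1$ are at most $1$. So $Qu'\le2au$ and $Q^Tu\le2au'$.

For each row $e$, make $s$ independent trials. A trial picks the pair $(v,f)$ with probability $|M_{ev}||M'_{fv}|\,u'_f/(2au_e)$, and picks nothing with the remaining probability. It can be carried out by picking $v$ and then $f$ from precomputed tables. If $u_e\le u'_f$, add
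$$\mathrm{sign}(M_{ev}M'_{fv})\,\frac{2a\,u_e}{s\,u'_f}$$
to $X_1(e,f)$.

The expectation of $X_1$ is the part of $MM'^T$ on which $u_e\le u'_f$. Each trial has norm at most $2a/s$. The second moments at position $(e,f)$ sum to at most
$$\frac{2a}s\,Q_{ef}\min\Big(\frac{u_e}{u'_f},\frac{u'_f}{u_e}\Big).$$
So they sum to at most $4a^2/s$ along every row and every column. Matrix Bernstein gives $\|X_1-\mathbf EX_1\|\le\eta/2$. Treat the positions with $u_e>u'_f$ symmetrically to obtain $X_2$. ∎

### 9.4 Proof of Theorem 9.1

Scale $L$ to have largest degree $1$, so that $\|B\|^2\le2$. Let $G_t=tK_t=(L+I/t)^{-1}$. Then $\|BG_tB^T\|\le2t$.

On $\mathbf 1^\perp$, both $L^+$ and $G_t$ have norm at most $\kappa$, and $L^+-G_t=L^+G_t/t$. So $\|B(L^+-G_t)B^T\|\le2\kappa^2/t$.

The resolvent identity gives $G_{2t}-G_t=tK_{2t}K_t$. Letting $t$ double from $\eta/8$ until it exceeds $8\kappa^2/\eta$, we obtain
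$$\Big\|BL^+B^T-\frac1{\sqrt2}\sum_tC_{2t}\,C_t'^{\,T}\Big\|\le\frac\eta2,\qquad\text{where } C'_t=\sqrt t\,BK_t^T .$$
The sum has $k=O(\log(\kappa/\eta))$ terms. Since $L^T$ satisfies the same hypotheses as $L$, Lemma 9.3 applies to $C'_t$ as well as to $C_{2t}$.

Apply Lemma 9.3 to each factor, and then Lemma 9.4 to each product, all with accuracy $\eta/(40k)$. Each term is approximated within $\eta/(2k)$. Adding the results proves the theorem. ∎

## 10 Sparsifying the Inverse

A directed graph need not satisfy (6) with small $\sigma$, as Example 3 shows. Adding a faint copy of $H$ repairs this while barely changing the inverse. It also turns the coefficients in (H.2) into differences across edges of the graph, so that Theorem 9.1 applies to them.

> **SparseInverse$(L,\epsilon)$**
> 1. If $L=L^T$, set $F=L$ and $\rho=1$. Otherwise obtain $F$ and $\rho$ from Lemma 6.1, using a chain that ends in a single vertex.
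> 2. Run Hierarchy$(F)$ to obtain $H$, the functions $\varphi_e$, and $\Delta,\Theta$. Undo the scaling of $F$ in the weights of $H$.
> 3. Set $\gamma=\epsilon/(4\rho\Theta)$, $\theta=2\Delta/\gamma$ and $L'=L+\gamma H$. Let $B$ be the weighted incidence matrix of $\gamma H$. Let $R$ be the matrix with columns $\varphi_e/\sqrt{\gamma w_e}$.
> 4. Apply Theorem 9.1 to $L'$ and $B$, with $\sigma=5\theta+1$ and $\eta=\epsilon/(10\theta)$, to obtain $X_1,X_2$.
> 5. Return $F$, $Z_1=[\,RX_1\ \ R\,]$ and $Z_2=[\,R\ \ RX_2\,]$.

*Proof of Theorem 1.1.* In both cases of step 1, (Z.3) holds and
$$\frac{\|g\|_F}\rho\ \le\ \max_{\|f\|_F=1}f^TLg\ \le\ 5\|g\|_F\qquad\text{for all } g. \tag{11}$$
In the directed case, this follows from (E.1) and (E.2) after subtracting a constant from $g$.

Write $\equiv$ for equality up to a constant function. By (H.2), $RBh\equiv h|_V$. By (H.1), at most $2\Delta$ columns of $R$ vary across any one edge of $F$. So Cauchy–Schwarz and (H.3) give
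$$\|Rc\|_F^2\le\theta\|c\|^2\qquad\text{for all } c. \tag{12}$$

In particular, $\|h|_V\|_F\le\sqrt\theta\,\|Bh\|$. Together with (11), this gives
$$|f^TL'h|\le(5\theta+1)\|Bf\|\|Bh\|\le\sigma\|f\|_{L'}\|h\|_{L'} .$$
So $L'$ satisfies (6). It is Eulerian and has $\tilde O(m)$ arcs. By (H.3), its parameter $\kappa$ is $(n\kappa/\epsilon)^{O(1)}$. As $\sigma$ and $1/\eta$ are $\tilde O(1)$, Theorem 9.1 gives the running time. Property (Z.1) follows because $R$, $X_1$ and $X_2$ all have sparse rows.

To prove (Z.2), fix $g$ and let $b=Lg$. Let $b'$ extend $b$ by zero to $V'$, and let $h=L'^+b'$. Since $b\perp\mathbf 1$, the identity in (H.2) gives $B^TR^Tb=b'$. So, with $\Pi=BL'^+B^T$,
$$R\,\Pi R^Tb=RBh\equiv h|_V .$$

We first compare $h|_V$ with $g$. Outside $V$, the equation $L'h=b'$ says that $Hh=0$. So $h$ has the least $H$-energy among all extensions of $h|_V$, and (H.4) gives $\|h\|_H\le\sqrt\Theta\,\|h|_V\|_F$.

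Given $f$ on $V$, let $\hat f$ be its extension from (H.4). Multiplying $L'h=b'$ by $\hat f^T$ gives
$$f^TL(g-h|_V)=\gamma\,\hat f^THh\le\gamma\Theta\,\|f\|_F\,\|h|_V\|_F .$$
By (11), $\|g-h|_V\|_F\le(\epsilon/4)\|h|_V\|_F$. Therefore $\|g-h|_V\|_F\le(\epsilon/2)\|g\|_F$.

Finally, $Z=R(X_1+X_2^T)R^T$. By (11) and (12), $\|R^Tb\|\le5\sqrt\theta\,\|g\|_F$. Hence
$$\|Zb-h|_V\|_F\le\sqrt\theta\,\|X_1+X_2^T-\Pi\|\,\|R^Tb\|\le5\theta\eta\,\|g\|_F=\frac\epsilon2\|g\|_F .$$
Adding the two errors proves (Z.2). ∎

## 11 Final Remarks

Theorem 1.1 extends to related matrices. Suppose $M$ is non-singular, has non-positive off-diagonal entries, and has non-negative row and column sums. Then $M$ is a principal submatrix of an Eulerian Laplacian with one extra vertex. Subtracting that vertex's row from the other rows of $Z_1$ and $Z_2$ gives an approximate inverse of $M$, and at most doubles the number of entries per row.

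Similarly, let $L$ be the Laplacian of any strongly connected graph, and suppose we are given a positive vector $\pi$ with $\pi^TL=0$. Then $\mathrm{diag}(\pi)L$ is Eulerian. If $Z$ is computed for that matrix, then $Z\,\mathrm{diag}(\pi)$ is an approximate inverse of $L$.

We leave several questions open. Our exponents are far too large for practice, and we do not know the right dependence on $\epsilon$. The sparsity depends on $\log\kappa$, and we have not tried to remove this dependence by contracting heavy edges as in [ST11]. For directed graphs, we do not know whether $F$ can be replaced by $U$ in (Z.2).
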